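\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\fail}{\mathrm{FAIL}}
\newcommand{\rel}{\mathrm{REL}}
\newcommand{\Olog}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A Deterministic Fully Polynomial Time Approximation Scheme
for All Terminal Network Unreliability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The unreliability of a graph is the probability that it is disconnected
after its edges fail independently at random. Karger gave a fully
polynomial randomized approximation scheme for this quantity, and a
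deterministic scheme for very reliable graphs. He asked whether the
remaining graphs also admit a deterministic scheme. We give a
{\em deterministic fully polynomial} approximation scheme that works on
all graphs, for every fixed edge failure probability $p<1$. More
generally, the edges may have different failure probabilities, given as
part of the input, so long as these are bounded away from $1$. The
algorithm writes the reliability of the input as a signed combination of
the reliabilities of polynomially many graphs with logarithmically many
vertices, and evaluates those exactly.
\end{abstract}

\section{Introduction}

\subsection{The Problem}

Let $G$ be an undirected graph on $n$ vertices in which every edge $f$
fails independently with probability $p_f$. We write $\rel(G)$ for the
probability that the surviving edges connect all the vertices, and
$\fail(G)=1-\rel(G)$ for the {\em unreliability}. Exact computation is
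$\sharp\mathcal P$-hard~\cite{Valiant,ProvanBall}, so one asks for a
number in the range $(1\pm\epsilon)\fail(G)$.

Karger~\cite{Karger99} found such a number in randomized time polynomial
in the input size and $1/\epsilon$. His algorithm enumerates small cuts
when $\fail(G)$ is small, and simulates the edge failures when it is
large. For the first case he also gave a deterministic algorithm. If a
minimum cut fails with probability below $n^{-(2+\delta)}$, for a fixed
$\delta>0$, it takes $(n/\epsilon)^{\exp(O(\log_n 1/\epsilon))}$ time. He
left open whether the second case has a deterministic polynomial time
algorithm, even for constant $\epsilon$. Cut enumeration does not reach
this case, since many cuts may fail together and superpolynomially many
may matter.

\subsection{Our Results}

We give a deterministic {\em fully polynomial time approximation scheme}
(FPTAS) covering both cases. Throughout, $q\in(0,1/2]$ is a lower bound on
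the survival probabilities of the edges, and $N$ is the length of the
input.

\begin{theorem}\label{thm:main}
Given any graph $G$ with rational failure probabilities $p_f\le 1-q$, and
any $\epsilon\in(0,1)$, a deterministic algorithm finds a number in
$(1\pm\epsilon)\fail(G)$ in time $(N/\epsilon)^{C(q)}$, where
$C(q)=q^{-O(1)}$.
\end{theorem}

Nothing is assumed about the degrees, connectivity, or reliability of
$G$. The exponent does depend on $q$, so we do not obtain an FPTAS when
the failure probabilities tend to $1$ with $n$. The randomized algorithms
have no such restriction. Our constants are large, and we have not tried
to reduce them.

Most of the work goes into replacing the simulation.

\begin{theorem}\label{thm:additive}
Under the same hypothesis and in the same time bound, a deterministic
algorithm finds $\rel(G)$ to within additive error $\epsilon$.
\end{theorem}

The plan is as follows. Let $L$ be about $\log(n/\epsilon)$. Graphs with
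$O(L)$ vertices can be solved exactly. We express the reliability of a
larger graph through that of one graph with fewer vertices, plus signed
correction terms, which are reliabilities of other graphs. Simply
contracting a well-chosen edge can leave corrections of size $L/n$, as on
a cycle, and these accumulate too quickly. We therefore cancel the leading
corrections and bring the rest down to $(L/n)^{1+\gamma}$ for a constant
$\gamma>0$. This sums to $O(L)$ over all graph sizes, and as a result only
$e^{O(L)}$ terms ever need to be kept.

Section~\ref{sec:basic} states this reduction and derives both theorems
from it. The rest of the paper proves it. Section~\ref{sec:cells} divides
the graph into cells that have few minimal cuts through each edge.
Section~\ref{sec:contract} shows that either some edge is well insulated
from the boundary of its cell, in which case the leading corrections
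amount to a scalar factor, or the graph falls into small pieces with few
boundary vertices. In the latter case, Section~\ref{sec:reweight} offsets
a contraction by changing the failure probabilities of nearby edges.

\subsection{Related Work}

The randomized running time has been reduced repeatedly, by Harris and
Srinivasan~\cite{HarrisSrinivasan}, Karger~\cite{Karger20}, and Cen, He,
Li, and Panigrahi~\cite{CHLP}. Cen, Li, and Panigrahi~\cite{CLP} reach
$m^{1+o(1)}\epsilon^{-O(1)}$ on $m$-edge graphs. Guo and
Jerrum~\cite{GuoJerrum} gave a randomized scheme for $\rel(G)$ with
relative error. We know of no earlier deterministic FPTAS for $\fail(G)$
on general graphs, even for $p=1/2$. Yin and Zhang~\cite{YinZhang}
recently gave deterministic FPTASs for several spin systems of unbounded
degree. They too maintain short signed sums, but by a different method
that starts from a high temperature condition.

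Several of our tools are borrowed. Truncated inclusion-exclusion over
multiway cuts comes from~\cite{Karger99}, and the use of tree packings to
count cuts from~\cite{Karger00}. Bounding the number of minimal cuts by
constructing a random one is a method of percolation theory. Easo, Severo,
and Tassion~\cite{EST} use random walks for this, and later work uses
variants of the Contraction Algorithm~\cite{KargerStein}; see Hartarsky,
Severo, and Teixeira~\cite[Section~1.3]{HST}. Cong and Xu~\cite{CongXu}
use related accounting to count small cuts. Lemma~\ref{lem:bonds} is a
finite, quantitative result of this kind, and we do not claim its method
as new. The division into a well-connected case and a case with
replaceable pieces is modeled on parameterized
algorithms~\cite{KT,Meta}.

\section{The Basic FPTAS}
\label{sec:basic}

Give edge $f$ the {\em weight} $w_f=\ln(1/p_f)$, so that an edge set $F$
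fails entirely with probability $e^{-w(F)}$. A graph is {\em admissible}
if all its weights are at least $q$; the input is admissible. We always
contract edges with $p_f=0$, discard loops, and merge parallel edges by
adding their weights. For a vertex set $S$, let $d(S)$ be the weight of
the edges leaving it. We identify a vertex set $X$ with the subgraph it
induces, and write $d_X$ for cut weights in that subgraph. The graph $H/f$
is obtained from $H$ by identifying the ends of $f$.

In Sections~\ref{sec:counting} and~\ref{sec:incex}, $X$ is an admissible
graph all of whose cuts weigh at least $\lambda$. We put
$\Lambda=\lambda/q$ and assume
\begin{equation}\label{eq:large}
\lambda\ge 1000,\qquad \ln\Lambda\le\lambda/1000 .
\end{equation}

\subsection{Counting Multiway Cuts}
\label{sec:counting}

The weight of a vertex partition is the weight of the edges crossing it.
A {\em multicut} is the set of edges crossing a partition into connected
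{\em parts}; the empty set counts as a multicut. Its {\em quotient} is the
multigraph obtained by contracting each part (here we keep parallel edges
distinct). A {\em bond} is a multicut with two parts. A nonempty multicut
$F$ has at most $2w(F)/\lambda$ parts and at most $w(F)/q$ edges.

\begin{lemma}\label{lem:trees}
In time polynomial in $|X|$ and $\Lambda$ we can find at most $\Lambda$
spanning trees of $X$ such that every edge set $F$ shares at most
$8w(F)/\lambda$ edges with one of them.
\end{lemma}
\begin{proof}
Replace each edge $f$ by $\lfloor w_f/q\rfloor\ge w_f/(2q)$ parallel
copies. The result is $(\Lambda/2)$-edge-connected. Every
$2t$-edge-connected multigraph has $t$ edge-disjoint spanning
trees~\cite{NashWilliams,Tutte}, which can be found by matroid union using
at most $t$ copies of each edge. Take
$t=\lfloor\Lambda/4\rfloor\ge\Lambda/8$. The edges of $F$ have at most
$w(F)/q$ copies, and the claim follows by averaging.
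\end{proof}

\begin{lemma}\label{lem:count}
There are at most $\Lambda|X|^{16W/\lambda}$ partitions of weight at most
$W$, and they can be listed in time polynomial in this bound and $|X|$.
They induce at most $\Lambda(2b)^{16W/\lambda}$ partitions on any set of
$b\ge1$ vertices.
\end{lemma}
\begin{proof}
Such a partition is crossed by at most $j=\lfloor 8W/\lambda\rfloor$ edges
of one of the trees. Fix a root, and name each class by one of its
vertices, using the root for its own class. The partition is determined by
the crossing tree edges and the names of the classes just below them. This
leaves at most $|X|^{2j}$ possibilities per tree. For the last claim, take
the subtree spanned by the $b$ vertices and suppress its other vertices of
degree two. The resulting tree has at most $2b$ vertices, and the same
count applies.
\end{proof}

Call a family of edge sets {\em thin} if, for every $W$, at most
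$\Lambda e^{W/50}$ of its members weigh at most $W$. By
Lemma~\ref{lem:count}, the multicuts of $X$ form a thin family when
$|X|\le e^{\lambda/800}$. Summing over unit ranges of weight shows that a
thin family satisfies
\begin{equation}\label{eq:tail}
\sum_{F:\,w(F)>W}e^{-0.97\,w(F)}\le 2\Lambda e^{-0.95W}\le e^{-0.9W}
\qquad\text{for all }W\ge\lambda .
\end{equation}

\subsection{Inclusion-Exclusion}
\label{sec:incex}

Let $\phi$ be a $\{0,1\}$-valued function of the set of surviving edges of
$X$ that depends only on the connected components they form. For
$F\subseteq E(X)$ define
\begin{equation}\label{eq:hat}
\hat\phi(F)=\sum_{A\subseteq F}(-1)^{|A|}\,
\phi\bigl((E(X)\setminus F)\cup A\bigr).
\end{equation}
M\"obius inversion gives $\phi=\sum_F\hat\phi(F)\mathbf 1[F\text{ fails}]$.
Hence, for any bounded random variable $\psi$,
\begin{equation}\label{eq:expand}
\E[\psi\phi]=\sum_F\hat\phi(F)\,e^{-w(F)}\,\E[\psi\mid F\text{ fails}].
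\end{equation}
The coefficients are small, by the cancellation underlying Whitney's
broken circuit theorem~\cite{Whitney}.

\begin{lemma}\label{lem:coef}
If $F$ is not a multicut then $\hat\phi(F)=0$. If it is, the
sum~\eqref{eq:hat} can be restricted to a list of at most
$\Lambda^{3w(F)/\lambda}\le e^{0.003\,w(F)}$ sets $A$. The list does not
depend on $\phi$, and can be found in time polynomial in
$\Lambda^{3w(F)/\lambda}$ and $|X|$.
\end{lemma}
\begin{proof}
If $F$ is not a multicut, some edge of $F$ has its ends connected in
$X-F$. Toggling this edge in $A$ cancels the terms in pairs.

Otherwise, order the edges of $F$, and associate with $A$ its greedy
spanning forest $T$ in the quotient. The sets associated with $T$ are
obtained by adding to $T$ any subset of the edges that close a cycle with
earlier edges of $T$. They all give the same components, so their terms
cancel unless $T$ is the only such set. At most one term per forest
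remains. If $F$ has $k$ parts, the number of forests is at most
\[
\sum_{i<k}\binom{|F|}{i}\le\Lambda^{k-1}(1+1/\Lambda)^{|F|}
\le\Lambda^{2w(F)/\lambda}e^{w(F)/\lambda}\le\Lambda^{3w(F)/\lambda}.
\qedhere
\]
\end{proof}

\subsection{Small Failure Probabilities}

For very reliable graphs it is enough to truncate~\eqref{eq:expand}.

\begin{lemma}\label{lem:reliable}
If the minimum cut of $G$ has weight $\lambda\ge10^5\ln(n/q)$, then a
number in $(1\pm\epsilon)\fail(G)$ can be found in time polynomial in $n$,
$\lambda/q$, and $1/\epsilon$.
\end{lemma}
\begin{proof}
Here~\eqref{eq:large} holds for $X=G$, and the multicuts are thin.
Apply~\eqref{eq:expand} with $\psi=1$ and $\phi$ the indicator of
disconnection. Keep the terms of weight at most
$W=2\lambda+2\ln(1/\epsilon)$. By~\eqref{eq:tail} the error is at most
$e^{-0.9W}\le\epsilon e^{-\lambda}\le\epsilon\,\fail(G)$. By
Lemmas~\ref{lem:count} and~\ref{lem:coef}, the time is polynomial in
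$\Lambda(n^{16}\Lambda^3)^{W/\lambda}\le n^{32}\Lambda^7/\epsilon$.
\end{proof}

\subsection{An Approximation Algorithm}

All other graphs are handled by the following reduction.

\begin{theorem}\label{thm:reduce}
There are absolute constants $\gamma>0$ and $\theta\in(3/4,1)$, and a
number $M_0=q^{-O(1)}$, with the following property. Let $G$ be an
admissible graph on $n$ vertices, and let $L\ge\max(1,\ln n)$ satisfy
$n\ge M_0L$. In time $e^{O(L)}$ we can find a possibly empty list of
numbers $c_0,c_1,\ldots$ and admissible graphs $G_0,G_1,\ldots$ such that
\begin{enumerate}
\item $\bigl|\rel(G)-\sum_i c_i\rel(G_i)\bigr|\le e^{-L}$;
\item every $G_i$ has fewer edges than $G$ and at most $n$ vertices, and
$G_0$ has fewer than $n$ vertices;
\item $|c_0|\le1$ and $\sum_{i\ge1}|c_i|^\theta\le(L/n)^{1+\gamma}$.
\end{enumerate}
\end{theorem}

The exponent $\theta<1$ is what allows small terms to be discarded, as is
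familiar in nonlinear approximation~\cite{DeVore}.

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Let $L=3\ln(2n^2/\epsilon)$ and $\eta=e^{-L/(1-\theta)}$. We maintain a
list of terms $(c,H)$, whose {\em value} is $\sum c\,\rel(H)$, starting
from $(1,G)$. In one round, we apply Theorem~\ref{thm:reduce} to each term
with at least $M_0L$ vertices, replacing it by the resulting terms with
their coefficients multiplied by $c$. We then discard all terms whose
coefficient has absolute value below $\eta$.

Define
\[
\Phi(k)=\prod_{M_0L\le j\le k}\bigl(1-(L/j)^{1+\gamma}\bigr)^{-1}.
\]
We have $\ln\Phi(n)=O(L/M_0^\gamma)$, which is at most $L/2$ once $M_0$
exceeds an absolute constant. For $k\ge M_0L$ we also have
$\Phi(k)=\Phi(k-1)+(L/k)^{1+\gamma}\Phi(k)$. So the sum of
$|c|^\theta\Phi(|V(H)|)$ over the list never increases. At all times,
therefore,
\[
\sum|c|^\theta\le e^{L/2}\qquad\text{and}\qquad
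\sum|c|\le e^{L/(2\theta)}\le e^{2L/3}.
\]
In one round, the replacements change the value by at most $e^{-L/3}$, and
the discarding changes it by at most $\eta^{1-\theta}e^{L/2}=e^{-L/2}$. At
most $\eta^{-\theta}e^{L/2}=e^{O(L)}$ terms are kept.

Every replacement removes an edge. After $n^2$ rounds, then, all graphs
have fewer than $M_0L$ vertices, and the error is at most
$2n^2e^{-L/3}=\epsilon$. We solve each remaining graph exactly in time
$e^{O(M_0L)}$ by Buzacott's recursion~\cite{Buzacott}. For every vertex set
$U$ and $v\in U$, conditioning on the component of $v$ gives
$1=\sum_{v\in S\subseteq U}\rel(S)e^{-d_U(S)}$, which determines $\rel(U)$
from smaller sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the weight $\lambda=O(N)$ of a minimum cut. Use
Lemma~\ref{lem:reliable} if it applies. Otherwise
$\fail(G)\ge e^{-\lambda}\ge(q/n)^{10^5}$, and we use
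Theorem~\ref{thm:additive} with error $\epsilon(q/n)^{10^5}$.
\end{proof}

\begin{remark}
We describe the algorithms with real arithmetic, but polynomially many
bits suffice. Changing a weight by $\delta$ changes $\fail$ by a factor of
at most $e^{|\delta|}$. The nonempty lists constructed below have error at
most $e^{-1.8L}$. This leaves room to round new weights upward, and
coefficients toward zero, to $O(L)$ bits after every step. The thresholds
can be rounded as well, and Lemma~\ref{lem:balance} needs only rational
linear algebra.
\end{remark}

\section{Decomposing the Graph}
\label{sec:cells}

We now fix $G$ and $L$ as in Theorem~\ref{thm:reduce}. To {\em give up} is
to return the empty list, which is correct if $\rel(G)\le e^{-L}$. In
particular we may assume that $G$ is connected. Set
\[
\beta=10^{-5},\quad\gamma=\beta/5,\quad\theta=1-\beta/10,\qquad
M=n/L,\quad\ell=\ln M,\quad\lambda=0.4\,\ell,\quad\Lambda=\lambda/q .
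\]
Note that $\ell\le L$. The notation $\Olog(\cdot)$ hides a factor
$\Lambda^{O(1)}$, with absolute constants. We choose $M_0=q^{-O(1)}$ so
large that, for $M\ge M_0$, each of the finitely many $\Olog(1)$
quantities below is at most $M^{\beta/100}$, and $\lambda/\ln\Lambda$
exceeds any required absolute constant. Then~\eqref{eq:large} holds.

An edge set is {\em light} if it weighs at most $3\lambda$, and
{\em heavy} otherwise. We use the bound~\eqref{eq:tail} at two values of
$W$:
\begin{equation}\label{eq:two}
\sum_{F\text{ heavy}}e^{-0.97\,w(F)}\le M^{-1.08},\qquad
\sum_{w(F)>2L}e^{-0.97\,w(F)}\le e^{-1.8L}\le M^{-1.8}.
\end{equation}

\subsection{Weak Sets}

Call a nonempty vertex set $S$ {\em weak} if $d(S)<0.9\,\ell$. Unless the
graph is very unreliable, a few vertices meet all weak sets.

\begin{lemma}\label{lem:weak}
In polynomial time we can find a set $Q$ meeting every weak set. If
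$\rel(G)>e^{-L}$, then $|Q|\le2nM^{-0.1}$.
\end{lemma}
\begin{proof}
Since $d(S\setminus T)+d(T\setminus S)\le d(S)+d(T)$, the minimal weak
sets are pairwise disjoint. Start from the set $Q$ of all vertices. While
$|Q|\ge2$, remove any vertex $v$ for which every cut separating $v$ from
$Q-v$ weighs at least $0.9\,\ell$. This yields a minimal set meeting all
weak sets, so $|Q|$ is the number of minimal weak sets.

Suppose $|Q|\ge2$. Repeatedly take a minimal weak set not yet known to
have a surviving boundary edge, and examine its boundary edges until one
is found to survive. With conditional probability at least $M^{-0.9}$ none
does, and $G$ is disconnected. A surviving edge rules out at most two of
the sets. Thus $\rel(G)\le(1-M^{-0.9})^{|Q|/2}$. If $\rel(G)>e^{-L}$, this
gives $|Q|\le2LM^{0.9}=2nM^{-0.1}$.
\end{proof}

If $Q$ is larger than this we give up. Otherwise, breaking the graph along
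cuts of weight below $\lambda$ is cheap. To {\em split} a class of a
partition is to divide it in two. The {\em cost} of the split is the
weight between the two new classes.

\begin{lemma}\label{lem:split}
Suppose a partition of $G$ is obtained from the trivial one by splits, and
that the splits of cost at least $\lambda$ have total cost $W$. Then the
partition weighs at most $9W+4\ell|Q|$.
\end{lemma}
\begin{proof}
If there are $k$ classes, the weight is at most $W+\lambda k$. At least
$k-|Q|$ classes are not weak, so $0.9\,\ell(k-|Q|)\le2W+0.8\,\ell k$.
Hence $\lambda k\le8W+4\ell|Q|$.
\end{proof}

\subsection{Cells}
\label{sec:makecells}

Fix a {\em scale} $s$ with $1\le s\le M^\beta$, and let
\[
g(x)=\min\bigl\{\lambda\max(1,\sqrt{x/s}),\ L/\beta\bigr\}.
\]
Starting from the trivial partition, split off $S$ from a class $X$
whenever $0<|S|\le|X|/2$ and $d_X(S)<g(|S|)$. The final classes are the
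{\em cells}. Every cell $X$ satisfies
\begin{equation}\label{eq:iso}
d_X(S)\ge g(|S|)\ge\lambda\qquad\text{whenever }0<|S|\le|X|/2 .
\end{equation}
A {\em port} of a partition is an end of an edge that joins different
classes.

\begin{lemma}\label{lem:cells}
The cells have $\Olog(n/s)$ ports in all. In time $e^{O(L)}$ we can find
the cells and list their cuts of weight at most $L/\beta$.
\end{lemma}
\begin{proof}
A split of cost at least $\lambda$ has $|S|>s$. We pay for it by charging
$\lambda/\sqrt{s|S|}$ to each vertex of $S$. The sets through which a
given vertex is charged at least halve in size each time, so its total
charge is at most $4\lambda/s$. By Lemma~\ref{lem:split} the partition
weighs $O(\ell n/s)$. It is therefore crossed by $\Olog(n/s)$ edges.

To look for a split of $X$, first compute a minimum cut. If this weighs at
least $\lambda$, then Lemma~\ref{lem:trees} applies. A cut of weight at
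most $L/\beta$ is then determined by a set of at most
$j=8L/(\beta\lambda)$ edges of one of the trees. Each tree has at most
$M^j(1+1/M)^n=e^{O(L)}$ such sets, and we try them all.
\end{proof}

\subsection{Counting Cuts in a Cell}

A cell may be far too large for Lemma~\ref{lem:count} to be useful. We
count instead the bonds through one edge, by a contraction process that
always grows a smallest cluster. In this subsection $X$ is a cell.

\begin{lemma}\label{lem:bonds}
For every edge $f$ of $X$, the bonds $B$ of $X$ containing $f$ satisfy
$\sum_B e^{-w(B)/100}\le1$.
\end{lemma}
\begin{proof}
Begin with every vertex in its own cluster. While there are at least two
clusters, {\em select} a cluster $C$ with fewest vertices. Choose an edge
leaving $C$ with probability proportional to its weight, and merge the
clusters at its ends. Selected clusters have at most $|X|/2$ vertices.
Those that contain a given vertex at least double in size each time, so
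the sum of $1/g(|C|)$ over them is at most
\[
\Sigma=\sum_{0\le j\le\log_2n}\frac1{g(2^j)}
\le\frac{\log_2s+5}{\lambda}+\frac{\beta(\log_2n+1)}{L}\le7\beta .
\]

Say that a bond is {\em found} if one of its sides is selected. We claim
that $B$ is found with probability at least $e^{-w(B)/200}$. This suffices.
Indeed, each side of a bond through $f$ contains an end of $f$. So
by~\eqref{eq:iso}, in every run, the sum of $1/w(B)$ over the found bonds
through $f$ is at most $2\Sigma\le1$. Take expectations, and note that
$e^{-w/200}/w\ge e^{-w/100}$ for $w\ge\lambda$.

To prove the claim, write $d_X(C)=a(C)+b(C)$, where $b(C)$ is the weight
contributed by edges of $B$. Consider the modified process that may not
choose edges of $B$, and that stops when it selects a side of $B$. Every
earlier selected cluster $C$ is a proper subset of a connected side, so
$a(C)\ge q$. The original process finds $B$ with probability at least the
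expectation, under the modified process, of $\prod_C a(C)/d_X(C)$, the
product being over these earlier clusters. We bound this product in every
run.

Call $C$ {\em bad} if $a(C)<g(|C|)/8$. Then
\[
\ln\frac{d_X(C)}{a(C)}\le
\begin{cases}
8b(C)/g(|C|)&\text{if $C$ is not bad,}\\
b(C)/g(|C|)+\ln\bigl(g(|C|)/q\bigr)&\text{if $C$ is bad.}
\end{cases}
\]
Charging to the two ends of each edge of $B$ gives
$\sum_C b(C)/g(|C|)\le2\Sigma\,w(B)$.

It remains to count the bad clusters. Fix $y\ge\lambda$. Those with
$y\le g(|C|)<2y$ form a forest under inclusion, and each has $a(C)<y/4$.
A leaf has $b(C)\ge3y/4$. If $C'$ has a single child $C$, then
$|C'\setminus C|\ge|C|$, and so $d_X(C'\setminus C)\ge y$. Edges outside
$B$ contribute at most $a(C)+a(C')<y/2$ to this cut. The leaves and these
differences are thus disjoint sets, each incident to weight at least $y/2$
of $B$. There are at most $4w(B)/y$ of them, so the forest has at most
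$8w(B)/y$ nodes. Summing over $y=\lambda,2\lambda,4\lambda,\ldots$ gives
\[
\sum_C\ln\frac{d_X(C)}{a(C)}
\le\Bigl(16\Sigma+O\Bigl(\frac{\ln\Lambda}{\lambda}\Bigr)\Bigr)w(B)
\le\frac{w(B)}{200}.\qedhere
\]
\end{proof}

A {\em contour} is a nonempty multicut whose quotient has no cut vertex.
Every bond is a contour, and the boundary of each part of a contour is a
bond.

\begin{corollary}\label{cor:contours}
The contours of $X$ containing a given edge $f$ form a thin family. Those
of weight at most $2L$ can be listed in time $e^{O(L)}$.
\end{corollary}
\begin{proof}
Order the edges, and list the parts of a contour $F$ as follows. The first
part contains a fixed end of $f$. Each later part contains the outer end
of the first edge leaving the union of the earlier parts. Every part is
thus specified by a bond through an edge that is already known. Give a
list of parts $K$ the mass $\prod_K e^{-d_X(K)/100}$. By
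Lemma~\ref{lem:bonds}, the extensions of a list by one part have total
mass at most that of the list. So the complete lists have total mass at
most $1$, which says that $\sum_F e^{-w(F)/50}\le1$. This proves thinness.

For the same reason, there are at most $e^{4L/100}$ partial lists of each
length with $\sum_K d_X(K)\le4L$. We generate them from the cuts listed in
Lemma~\ref{lem:cells}.
\end{proof}

\section{Contracting an Edge}
\label{sec:contract}

We continue with the cells at scale $s$. A vertex is {\em marked} if it is
a port or belongs to $Q$. There are $\Olog(n/s)$ marked vertices. A cell
is {\em large} if it has more than $100s$ vertices.

A light contour of a large cell has at most six parts, so a largest part
has more than $9s$ vertices. The rest of the cell is the {\em pocket} of
the contour. The pocket is connected, and its boundary in the cell is
light. By~\eqref{eq:iso} the smaller side of a light cut has at most $9s$
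vertices, so the pocket has at most $9s$ vertices.

\begin{definition}
An edge of a large cell is {\em good} if no light contour containing it
has a marked vertex in its pocket.
\end{definition}

\subsection{When Some Edge Is Good}

A light contour through a good edge merely cuts off a small set from the
whole graph. The reliability of what remains hardly depends on which set
this is. So all these events together contribute only a scalar factor, up
to heavy terms.

\begin{lemma}\label{lem:good}
Given a good edge, we can find the list required by
Theorem~\ref{thm:reduce}.
\end{lemma}
\begin{proof}
Let $f$ be a good edge of the cell $X$, and consider a light contour
through $f$. Its pocket, and each part inside the pocket, contain no port
and are not weak. So every part $K$, including the largest, has
$d_X(K)\ge0.9\,\ell$. These weights sum to at most $6\lambda=2.4\,\ell$.
Hence every light contour through $f$ is a bond. It is also a cut of $G$,
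because its pocket has no port.

Let $\omega$ be the set of surviving edges of $G$, and let $\chi$ indicate
that an edge set connects $G$. Let $\phi$ indicate that the ends of $f$
are not connected by surviving edges of $X$. The difference
$\psi=\chi(\omega+f)-\chi(\omega)$ satisfies $\psi=\psi\phi$,
so~\eqref{eq:expand} gives
\begin{equation}\label{eq:first}
\rel(G/f)-\rel(G)=\sum_F\hat\phi(F)e^{-w(F)}
\bigl[\rel((G-F)/f)-\rel(G-F)\bigr].
\end{equation}
Only contours through $f$ contribute. For if $f\notin F$, all terms
of~\eqref{eq:hat} vanish. And if the quotient has a block not containing
$f$, then toggling an edge of that block cancels the terms in pairs. For a
light bond $B$ through $f$ we have $\hat\phi(B)=1$ and $\rel(G-B)=0$, so
its term is $e^{-w(B)}\rel((G-B)/f)$.

We now compare this term with $e^{-w(B)}\rel(G/f)$. Let $\phi_B$ indicate
that $B$ fails and that the ends of its edges lie in more than two
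surviving components of $X$. Since $B$ is a cut, $\phi_B$ depends only on
those components. Let $\xi\subseteq B$ be an independent resampling of the
surviving edges of $B$, and put
$\psi_B=\chi((\omega+f)\cup\xi)-\chi(\omega+f)$. If $B$ fails and
$\phi_B=0$, then $\omega+f$ already connects all the ends of $B$, and
$\psi_B=0$. Thus $\psi_B\mathbf 1[B\text{ fails}]=\psi_B\phi_B$,
and~\eqref{eq:expand} gives
\begin{multline}\label{eq:second}
e^{-w(B)}\bigl[\rel(G/f)-\rel((G-B)/f)\bigr]\\
=\sum_F\hat\phi_B(F)e^{-w(F)}
\bigl[\rel((G-(F\setminus B))/f)-\rel((G-F)/f)\bigr].
\end{multline}
Here~\eqref{eq:hat} vanishes unless $F$ strictly contains $B$. In that
case $B$ is a bond of the quotient and so lies in one block. As before,
$F$ must be a contour. It has at least three parts, so it is heavy.

Substituting~\eqref{eq:second} into~\eqref{eq:first} yields
\[
\rel(G)=\Bigl(1-\sum_{B}e^{-w(B)}\Bigr)\rel(G/f)+\sum_{i\ge1}c_i\rel(G_i),
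\]
where $B$ ranges over the light bonds through $f$. The first coefficient
lies in $[0,1]$ by Lemma~\ref{lem:bonds}. Every other term comes from a
heavy contour $F$ through $f$. If $F$ has $k\le2w(F)/\lambda$ parts, then
it contains fewer than $2^k$ bonds. It therefore accounts for at most
$2^{k+1}\le e^{0.02\,w(F)}$ terms. Each has
$|c_i|^\theta\le e^{-0.99\,w(F)}$ by Lemma~\ref{lem:coef}.
Corollary~\ref{cor:contours} and~\eqref{eq:two} now give
$\sum_{i\ge1}|c_i|^\theta\le M^{-1.08}\le M^{-1-\gamma}$. They also show
that the terms with $w(F)\le2L$ can be listed in time $e^{O(L)}$, and that
dropping the others causes error at most $e^{-1.8L}$. All the graphs are
admissible and have fewer edges than $G$.
\end{proof}

\subsection{When No Edge Is Good}

If there is no good edge, then pockets around marked vertices reach every
edge of every large cell. We show that a few pockets per marked vertex
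cover all of these. The graph can then be cut up almost as cheaply as a
path.

\begin{lemma}\label{lem:pieces}
If no edge is good at scale $s$, then in time $e^{O(L)}$ we can partition
$G$ into {\em pieces} with $\Olog(n/s)$ ports in all, such that each piece
has at most $100s$ vertices and no cut of weight below $\lambda$.
\end{lemma}
\begin{proof}
Consider a large cell and its trees from Lemma~\ref{lem:trees}. Each tree
orders the vertices by a preorder traversal. The boundary of a pocket
contains at most $24$ edges of some tree. A walk around that tree crosses
this boundary at most $48$ times, so the pocket consists of at most $25$
maximal intervals of that tree's order.

We choose pockets in $25$ rounds. In the first round, the {\em active}
vertices are the marked ones. In later rounds, they are the vertices of
the cell that lie outside the union $U$ of the chosen pockets but are
adjacent to it. For each active vertex $v$ and each tree, consider the
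pockets containing $v$, if any, and their maximal intervals around $v$.
Choose one pocket whose interval extends furthest to the left, and one
whose interval extends furthest to the right. A pocket has at most
$3\Lambda$ boundary edges in the cell. So each later round multiplies the
number of chosen pockets by at most $1+6\Lambda^2$, and we choose
$\Olog(n/s)$ pockets over all cells.

Let $A$ be a pocket containing a marked vertex, and fix a tree for which
$A$ has at most $25$ intervals. The first round covers one of them. If
$A\not\subseteq U$ at the start of a later round, then $A$ contains an
active vertex, because $A$ is connected. That round covers the interval of
this vertex, which was not covered before. So in the end $A\subseteq U$.

Since no edge is good, every edge of a large cell has an end in such a
pocket $A$, and hence in a chosen pocket. Delete the boundaries of the
chosen pockets, and split each cell into its remaining components. This
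costs $\Olog(n/s)$. Every class is now a cell that was not large, a subset
of a pocket, or a single vertex. Finally, split along cuts of weight below
$\lambda$ for as long as possible. Lemma~\ref{lem:split}, applied to all
the splits made since the trivial partition, bounds the weight by
$\Olog(n/s)$. The bound on the ports follows.
\end{proof}

\section{Reweighting Edges}
\label{sec:reweight}

We look for a good edge at the two scales $s_1=M^\beta$ and
$s_2=M^{\beta/2}$. If there is one, Lemma~\ref{lem:good} applies.
Otherwise, Lemma~\ref{lem:pieces} gives a partition into {\em coarse}
pieces and another into {\em fine} pieces. Choose $P=\Olog(1)$ so that
they have at most $Pn/s_1$ and $Pn/s_2$ ports respectively. Every piece
has a port, so the same bounds hold for the numbers of pieces. Since
$100s_1\le e^{\lambda/800}$, the multicuts of every piece form a thin
family.

The rest of the graph sees a coarse piece only through its ports. We will
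find a coarse piece with few ports and many edges that rarely matter. We
then change the failure probabilities of these edges, so that one becomes
zero and the first order effects on the ports cancel. The edges will lie
in different fine pieces, which keeps the second order effects small.

\subsection{Edges That Rarely Matter}

For an edge $f$ of a fine piece $Y$, let $\rho(f)$ be the probability that
its ends are not connected by surviving edges of $Y$. We need $\rho(f)^2$
to be well below $1/M$. The connectivity of $Y$ alone does not give this.
We use the fact that two breaks in series leave a {\em stray} component,
meaning a surviving component of $Y$ that contains no port.

\begin{lemma}\label{lem:rare}
Let $Y$ be a fine piece with at most $1000P$ ports and at least
$s_2/(10P)$ vertices. If $Y$ has a stray component with probability at
most $\sigma^2$, where $\sigma>0$, then some edge $f$ of $Y$ has
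$\rho(f)\le\Olog(\sigma/s_2)+1/M$.
\end{lemma}
\begin{proof}
Represent each light two-way cut of $Y$ by its side $S$ that avoids a
fixed port. Group these cuts according to the ports in $S$. By
Lemma~\ref{lem:count} there are $\Olog(1)$ groups. If two distinct cuts
$S,S'$ in one group fail, then $S\triangle S'$ is a nonempty union of
components with no port, and there is a stray component.

Order the cuts in a group. If the probability that one of them fails
exceeds $\sigma$, take the shortest initial segment for which this is
true, and call its last cut {\em exceptional}. Harris's
inequality~\cite{Harris} says that two decreasing events in a product
space are nonnegatively correlated. So the probability that some later cut
fails is at most $\sigma^2/\sigma=\sigma$. Thus in every group, the
probability that some nonexceptional cut fails is at most $2\sigma$.

The exceptional cuts contain $\Olog(1)$ edges. Let $E'$ be the set of the
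other edges of $Y$, so that $|E'|\ge|Y|/2$. Let $F$ be the random multicut
whose parts are the surviving components of $Y$. All of $F$ fails, so
by~\eqref{eq:two} it is heavy with probability at most $1/M$. If $F$ is
light and meets $E'$, then some nonexceptional light cut fails, and
$|F|\le3\Lambda$. Hence
\[
\sum_{f\in E'}\Pr[f\in F\text{ and $F$ is light}]=\Olog(\sigma).
\]
Since $\rho(f)=\Pr[f\in F]$, the lemma follows by averaging.
\end{proof}

Let $\rho_0=M^{-1/2-\beta/5}$.

\begin{lemma}\label{lem:batch}
If $\rel(G)>e^{-L}$, then some coarse piece with at most $1000P$ ports
contains at least $M^{\beta/4}$ fine pieces, each of which has an edge $f$
with $\rho(f)\le\rho_0$.
\end{lemma}
\begin{proof}
A stray component disconnects $G$, and different fine pieces are
independent. So their probabilities of having a stray component sum to at
most $L=n/M$. Discard a fine piece if
\begin{enumerate}
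\item it has fewer than $s_2/(10P)$ vertices;
\item it has more than $1000P$ ports;
\item it has a stray component with probability above $1000s_2/M$;
\item it lies in a coarse piece with more than $1000P$ ports; or
\item it is not contained in any coarse piece.
\end{enumerate}
By the bounds on the numbers of pieces and ports and on the sizes of
pieces, each of the first four rules discards at most $n/10$ vertices. A
piece discarded by the last rule contains a coarse port, so that rule
discards at most $100s_2Pn/s_1\le n/10$ vertices.

At least $n/(200s_2)$ fine pieces remain, and they lie in at most $Pn/s_1$
coarse pieces. One coarse piece therefore contains at least
$s_1/(200Ps_2)\ge M^{\beta/4}$ of them. By Lemma~\ref{lem:rare}, each has
an edge with $\rho(f)=\Olog\bigl((Ms_2)^{-1/2}\bigr)
=\Olog(M^{-1/2-\beta/4})\le\rho_0$.
\end{proof}

Truncating~\eqref{eq:expand} at weight $2L$ computes every $\rho(f)$ to
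within $M^{-1.8}$ in time $e^{O(L)}$. So we can either give up correctly,
or find a coarse piece and edges as in Lemma~\ref{lem:batch}, with
$2\rho_0$ in place of $\rho_0$.

\subsection{Balancing}

A linear dependence among the first order effects would make them cancel,
but it might push a weight into the forbidden range $(0,q)$. The next
lemma avoids this by allowing each failure probability to rise only by a
prescribed factor. Its proof combines outlier
removal~\cite{DunaganVempala} with rounding at a vertex of a polytope, in
the manner of Beck and Fiala~\cite{BeckFiala}.

\begin{lemma}\label{lem:balance}
Let $a_1,\ldots,a_k\in\mathbb R^D$ have Euclidean norm at most $1$, let
$h_1,\ldots,h_k\in[1+q,3]$, and let $0<\zeta<1$. Suppose that
$k>100D^3q^{-1}\ln((k+1)/\zeta^2)$. Then in polynomial time we can find
$x_i\in[0,1]\cup\{h_i\}$, at least one of them zero, such that
\[
\Bigl\|\sum_i(x_i-1)a_i\Bigr\|\le2\zeta D/q .
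\]
\end{lemma}
\begin{proof}
Put $\delta^2=q/(100D^2)$. For an index set $J$, initially
$\{1,\ldots,k\}$, let $C=\zeta^2I+\sum_{i\in J}a_ia_i^T$. While some
$i\in J$ has $a_i^TC^{-1}a_i>\delta^2$, remove it from $J$ and set $x_i=1$.
Each removal multiplies $\det C$ by $1-a_i^TC^{-1}a_i\le e^{-\delta^2}$.
Since $\zeta^{2D}\le\det C\le(k+1)^D$ throughout, the final $J$ is
nonempty. For $i\in J$ let $b_i=C^{-1/2}a_i$. Then $\|b_i\|\le\delta$ and
$\zeta^2C^{-1}+\sum_Jb_ib_i^T=I$.

Let $y_i=1/(2h_i-1)$. Then $\frac12+y_i(h_i-\frac12)=1$ and $1-y_i\ge q$.
Consider the polytope of all $z\in[0,1]^J$ with
\[
\sum_J(z_i-y_i)(h_i-\tfrac12)b_i=0,\qquad\sum_J(z_i-y_i)b_ib_i^T=0 .
\]
It contains $y$. Find a vertex $z$; it has at most $2D^2$ fractional
coordinates. Set $x_i=0$ at these coordinates, or at one arbitrary
coordinate if there are none. Elsewhere in $J$ set
$x_i=\frac12+z_i(h_i-\frac12)\in\{\frac12,h_i\}$. Then
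$r=\sum_J(x_i-1)b_i$ has norm at most $6D^2\delta$. If $J'$ is the set of
indices with $x_i=\frac12$, then
\[
\Gamma=\zeta^2C^{-1}+\sum_{J'}b_ib_i^T
\succeq\zeta^2C^{-1}+\sum_J(1-y_i)b_ib_i^T-2D^2\delta^2I
\succeq\frac q2I .
\]

Finally, subtract $b_i^T\Gamma^{-1}r$ from $x_i$ for each $i\in J'$. The
change is at most $12D^2\delta^2/q<\frac12$ in absolute value, so $x_i$
stays in $[0,1]$. The sum $\sum_J(x_i-1)b_i$ becomes
$\zeta^2C^{-1}\Gamma^{-1}r$. Multiplying by $C^{1/2}$ and using
$\|C^{-1/2}\|\le1/\zeta$, we get
$\|\sum_i(x_i-1)a_i\|\le12\zeta D^2\delta/q\le2\zeta D/q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduce}}

Let $X$ be the coarse piece we have found. For a partition $\tau$ of its
ports, let $\phi_\tau$ indicate that every surviving component of $X$
contains a port, and that these components induce $\tau$. Let
$\nu(\tau)=\E\phi_\tau$. Form $G_\tau$ from $G$ by deleting the edges and
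the non-port vertices of $X$, and identifying the ports in each class of
$\tau$. Conditioning on the edges of $X$ gives
\begin{equation}\label{eq:condition}
\rel(G)=\sum_\tau\nu(\tau)\rel(G_\tau).
\end{equation}
Call $\tau$ {\em common} if it is induced by a partition of $X$ of weight
at most $3\lambda$. By Lemma~\ref{lem:count}, the number $D$ of common
partitions is $\Olog(1)$.

Take $\zeta=M^{-2}$, and take $k=\Olog(1)$ large enough for
Lemma~\ref{lem:balance}. Choose edges $f_1,\ldots,f_k$ with
$\rho(f_i)\le2\rho_0$, lying in distinct fine pieces
$Y_1,\ldots,Y_k\subseteq X$. Write $p_i$ and $w_i$ for their failure
probabilities and weights. Each $\nu(\tau)$ is multilinear in the $p_i$.
For $A\subseteq\{1,\ldots,k\}$, the mixed derivative $\partial_A\nu(\tau)$
is the expectation of an alternating sum of $\phi_\tau$ over the $2^{|A|}$
states of the edges $f_i$, $i\in A$. This sum vanishes unless, for every
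$i\in A$, the other surviving edges of $Y_i$ do not connect the ends of
$f_i$. These events are independent, with probabilities $\rho(f_i)/p_i$.
Therefore
\begin{equation}\label{eq:deriv}
\Bigl(\prod_{i\in A}p_i\Bigr)\sum_\tau|\partial_A\nu(\tau)|
\le(4\rho_0)^{|A|}.
\end{equation}

Let $a_i\in\mathbb R^D$ have a coordinate for each common $\tau$, equal to
\[
p_i\,\partial_i\nu(\tau)=\sum_{F\ni f_i}\hat\phi_\tau(F)e^{-w(F)}
\]
with the sum truncated at weight $2L$. The truncation error is at most
$M^{-1.8}$, and $\|a_i\|\le1$ by~\eqref{eq:deriv}. Let $h_i=e^{w_i}$ if
$w_i<2q$, and $h_i=e^q$ otherwise. Apply Lemma~\ref{lem:balance}, and
obtain $G_0$ from $G$ by changing each $p_i$ to $x_ip_i$.

If $x_i=h_i$, then $f_i$ either is deleted or keeps weight at least $q$.
If $x_i\le1$, its weight does not fall. So $G_0$ is admissible. Some $x_i$
is zero, and that edge is contracted, so $G_0$ has fewer vertices and
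edges than $G$. Let $\nu'$ and $w'$ refer to the new probabilities.
Equation~\eqref{eq:condition} holds for them too, so
\begin{equation}\label{eq:final}
\rel(G)=\rel(G_0)+\sum_\tau c_\tau\rel(G_\tau),\qquad
c_\tau=\nu(\tau)-\nu'(\tau)
=\sum_F\hat\phi_\tau(F)\bigl(e^{-w(F)}-e^{-w'(F)}\bigr).
\end{equation}
We return this list, with the sums over $F$ truncated at weight $2L$ and
zero terms omitted. By Lemmas~\ref{lem:count} and~\ref{lem:coef} this
takes time $e^{O(L)}$. Each $G_\tau$ is admissible and has fewer edges
than $G$. It remains to bound the truncation error and the coefficients.

Each $f_i$ has lost weight at most $2q\le1$. A multicut $F$ that contains
$f_i$ divides $Y_i$, and so has weight at least $\lambda$ inside $Y_i$.
Hence $w'(F)\ge0.99\,w(F)$, and
$|e^{-w(F)}-e^{-w'(F)}|\le e^{-0.99\,w(F)}$. At most one $\phi_\tau$ is
nonzero on any edge set, so Lemma~\ref{lem:coef} shows that the integers
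$\hat\phi_\tau(F)$ satisfy $\sum_\tau|\hat\phi_\tau(F)|\le e^{0.003\,w(F)}$.
By~\eqref{eq:two}, the truncation changes the coefficients by at most
$e^{-1.8L}$ in total.

If $\tau$ is not common, then~\eqref{eq:hat} shows that
$\hat\phi_\tau(F)=0$ for every light $F$. Since $x\mapsto x^\theta$ is
subadditive, we have, with or without truncation,
\[
\sum_{\tau\text{ not common}}|c_\tau|^\theta
\le\sum_{F\text{ heavy}}e^{-0.97\,w(F)}\le M^{-1.08}.
\]

If $\tau$ is common, we use multilinearity to write
\[
\nu'(\tau)-\nu(\tau)=\sum_{A\ne\emptyset}
\Bigl(\prod_{i\in A}(x_i-1)p_i\Bigr)\partial_A\nu(\tau).
\]
By the choice of the $x_i$, the terms with $|A|=1$ sum to
$\Olog(M^{-1.8})$. By~\eqref{eq:deriv} and $|x_i-1|\le2$, the others total
at most $\sum_{j\ge2}\binom kj(8\rho_0)^j=\Olog(M^{-1-2\beta/5})$ in
absolute value. Truncation adds at most $M^{-1.8}$. Since
$\theta(1+2\beta/5)>1+\beta/4$, the common partitions contribute
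$\Olog(M^{-1-\beta/4})$ to $\sum_\tau|c_\tau|^\theta$. Altogether,
\[
\sum_\tau|c_\tau|^\theta\le M^{-1-\beta/5}=(L/n)^{1+\gamma}.
\]
This proves Theorem~\ref{thm:reduce}, and with it
Theorems~\ref{thm:main} and~\ref{thm:additive}.\qed

\section{Conclusion}

Randomness is not needed for a fully polynomial approximation of network
unreliability when the edge failure probabilities are bounded away from
$1$. The main remaining question is whether this hypothesis can be
dropped. We use it to conclude that a cut of small weight has few edges.
This keeps down both the number of ports and the number of bonds through
an edge, and neither bound survives when a vertex can have many edges of
tiny weight.

Theorem~\ref{thm:additive} also approximates $\rel(G)$ with small relative
error whenever $\rel(G)\ge n^{-O(1)}$. It says nothing useful when
$\rel(G)$ is exponentially small, and a deterministic counterpart of the
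Guo--Jerrum algorithm would be of interest. Finally, our exponent is far
too large for practical use, while the best randomized algorithm takes
almost linear time. We do not know how much of this gap is necessary.

\end{document}
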